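\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Local limit theorem for the tagged particle]{Local limit theorem with optimal rates for the tagged particle in symmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

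\begin{abstract}
We prove a local limit theorem for a tagged particle in the symmetric simple exclusion process on $\Z^d$, $d\ge2$, at any density. It holds both given the initial configuration and on average, with the optimal rate in each case. The averaged law has an Edgeworth expansion up to relative order $t^{-d/2}$ and no further. We compute the obstruction, which makes the even cumulants of order $d+2$ and higher grow faster than linearly. The proofs rest on a diffusive decay estimate for the environment viewed by the particle, tilted by the position of the particle.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the speed at which the law of a tagged particle in the symmetric simple exclusion process becomes Gaussian. Background can be found in \cite{KLO}. We describe the model before giving the results.

Fix $d\ge2$ and $\rho\in(0,1)$. Particles live on $\Z^d$, at most one per site. Each of them tries to jump to each neighboring site at rate one, and succeeds if that site is empty. A particle starting from the origin is tagged, and $X_t$ is its position. Put $\Z^d_*:=\Z^d\setminus\{0\}$. The \emph{environment viewed by the particle} is the process $\eta_t\in\{0,1\}^{\Z^d_*}$, where $\eta_t(y)$ is the occupation of the site $X_t+y$. It is Markov, and reversible for the Bernoulli product measure $\PP$ of density $\rho$. We write $\E$ for the expectation under $\PP$, $\|\cdot\|$ for the norm of $L^2(\PP)$, and $P_\eta$, $E_\eta$ for the law and the expectation given $\eta_0=\eta$. The quenched and averaged transition probabilities are
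\[
p_t(\eta,x):=P_\eta(X_t=x),\qquad \bar p_t(x):=\E[p_t(\cdot,x)].
\]

Kipnis and Varadhan \cite{KV} showed that, under the averaged law, $X_t/\sqrt t$ converges to a centered Gaussian vector of covariance $2D\,\mathrm{Id}$. The self-diffusion coefficient $D=D(\rho)$ is positive (see \cite{KLO}), and it is a smooth function of $\rho$ \cite{LOV}. We set
\[
\gamma_t(x):=\frac{e^{-|x|^2/(4Dt)}}{(4\pi Dt)^{d/2}},\qquad
\Gamma_t(x):=t^{-d/2}\exp\Big(-\frac{c|x|^2}{t+|x|}\Big),\qquad
\ell(t):=\begin{cases}\log t& d=2,\\ 1& d\ge3,\end{cases}
\]
where $c>0$ is a small constant depending only on $d$ and $\rho$. Here is our main result.

\begin{thm}\label{t.llt}
There are $c,C>0$, depending only on $d$ and $\rho$, such that for all $t\ge2$ and $x\in\Z^d$,
\begin{equation}\label{e.llt}
\|p_t(\cdot,x)-\gamma_t(x)\|\le C\sqrt{\frac{\ell(t)}t}\;\Gamma_t(x),\qquad
|\bar p_t(x)-\gamma_t(x)|\le C\,\frac{\ell(t)}t\;\Gamma_t(x).
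\end{equation}
For $\PP$-almost every $\eta$, as $t\to\infty$,
\begin{equation}\label{e.as}
\sup_{x\in\Z^d}|p_t(\eta,x)-\gamma_t(x)|=O\big(t^{-(d+1)/2}(\log t)^{3/2}\big).
\end{equation}
Both rates in \eqref{e.llt} are optimal: for all large $t$,
\begin{equation}\label{e.lower}
\Big\|\sum_x|p_t(\cdot,x)-\gamma_t(x)|\Big\|\ge c\sqrt{\frac{\ell(t)}t},\qquad
\sum_x|\bar p_t(x)-\gamma_t(x)|\ge c\,\frac{\ell(t)}t .
\end{equation}
\end{thm}

The two approximations can be refined. Let $L(t):=\log t$ if $d$ is even and $L(t):=1$ if $d$ is odd.

\begin{thm}\label{t.exp}
For each integer $0\le j<d/2$ there are a polynomial $\mathsf P_j$ on $\R^d$ with coefficients in $L^2(\PP)$ and a deterministic polynomial $\mathsf Q_j$, with $\mathsf P_0=\mathsf Q_0=1$, such that for all $t\ge2$ and $x\in\Z^d$,
\begin{align}
\Big\|p_t(\cdot,x)-\gamma_t(x)\sum_{j<d/2}t^{-j/2}\,\mathsf P_j(x/\sqrt t)\Big\|&\le Ct^{-d/4}L(t)\,\Gamma_t(x),\label{e.expq}\\
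\Big|\bar p_t(x)-\gamma_t(x)\sum_{j<d/2}t^{-j}\,\mathsf Q_j(x/\sqrt t)\Big|&\le Ct^{-d/2}L(t)\,\Gamma_t(x).\label{e.expa}
\end{align}
No finite sum of this form satisfies \eqref{e.expa} with $o(t^{-d/2}L(t))$ in place of $Ct^{-d/2}L(t)$.
\end{thm}

Our last theorem identifies what stops the expansion. Let $D'=dD/d\rho$ and
\[
\varphi_t(k):=\sum_xe^{ik\cdot x}\bar p_t(x),\qquad \chi:=\rho(1-\rho),\qquad \kappa:=D'-\frac{1-D}{\rho}.
\]

\begin{thm}\label{t.cum}
For all sufficiently small $\xi\in\R^d$, the quantity $t^{2+d/2}(\partial_t^2\log\varphi_t)(\xi/\sqrt t)$ converges as $t\to\infty$ to
\begin{equation}\label{e.Theta}
\Theta(\xi):=\frac{\chi}{(4\pi(1+D))^{d/2}}\bigg[\frac{\kappa^2|\xi|^2}{2(1+D)}+\Big(D'-\frac{\kappa D}{1+D}\Big)^2|\xi|^4\bigg]\exp\Big(\frac{D^2|\xi|^2}{1+D}\Big).
\end{equation}
Moreover $\kappa\le-1$, so that $\Theta(\xi)=\sum_{n\ge1}\vartheta_n|\xi|^{2n}$ with all $\vartheta_n>0$. The cumulant $\mathsf k_{2n}(t)$ of order $2n$ of a coordinate of $X_t$, under the averaged law, satisfies
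\begin{equation}\label{e.cum}
\mathsf k_{2n}''(t)\sim(-1)^n(2n)!\,\vartheta_n\,t^{n-2-d/2}\qquad(t\to\infty).
\end{equation}
\end{thm}

A few comments on these statements are in order.

For random walks among static conductances, rates of homogenization come from the decay of the environment viewed by the particle. This decay was studied by Mourrat \cite{M11}, by Gloria, Neukamm and Otto \cite{GNO}, and by de Buyer and Mourrat \cite{BM}. Quantitative central and local limit theorems in that setting are proved in \cite{M12,AN,DG}. Giunti and Mourrat \cite{GM} named the corresponding theory for the tagged particle as their long-term goal. The closest result in that direction is due to Giunti, Gu and Mourrat \cite{GGM}, who obtained diffusive upper bounds on the moments of $p_t$, and off-diagonal bounds of Carne--Varopoulos type. To our knowledge, neither a local limit theorem nor a rate in the central limit theorem has been published for this model. For conservative systems without a tagged particle, relaxation to equilibrium is treated in \cite{BZ,JLQY,GY}.

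Summing \eqref{e.llt} over $x$ and comparing with \eqref{e.lower} gives the exact order of the error in total variation. It also gives the Berry--Esseen bound $Ct^{-1/2}$ for the averaged law of each coordinate, in every dimension $d\ge2$.

By \eqref{e.cum}, the ratio $\mathsf k_{2n}(t)/t$ converges if $2n<d+2$, whereas $|\mathsf k_{2n}(t)|$ is of order $t\log t$ if $2n=d+2$ and of order $t^{n-d/2}$ if $2n>d+2$. Thus the fourth cumulant in the plane is of order $t\log t$, and the sixth in dimension three is of order $t^{3/2}$. Van Beijeren \cite{vB} derived such long-time corrections, for the current and super-Burnett correlations of a tracer, by non-rigorous mode-coupling arguments.

Concerning the proof, we differentiate the solution in one coordinate of the environment and commute this derivative with the semigroup by Duhamel's formula, as in \cite{GNO,BM}. We then take the Fourier transform in the site of differentiation, which gives an instance of the pull-through formula of polaron theory. Since the other particles diffuse, each Fourier mode is damped, and no heat kernel bound is needed. The decomposition by degree, with polynomial weights in the degree, is borrowed from Landim, Olla and Varadhan \cite{LOV}, and Gaussian weights are obtained by Davies' method. The main new step is to apply a Nash inequality to the \emph{time derivative} of the normalized quenched characteristic function. The correctors of all orders do not depend on time, so they drop out of this derivative and need not be constructed beforehand.

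After the notation, Section~\ref{s.core} proves the decay estimate, followed by the lemmas that it uses. Section~\ref{s.llt} deduces the upper bounds in Theorems~\ref{t.llt} and~\ref{t.exp}, and Section~\ref{s.cum} proves Theorem~\ref{t.cum}. The optimality statements are established in the last section.

\subsection{Notations}

The constants $c,C$ depend only on $d$, $\rho$ and the exponents $m,n$ under consideration. Functions are complex valued, $\langle g,u\rangle:=\E[\bar gu]$, and dots denote time derivatives. The product $k\cdot k'$ on $\C^d$ is bilinear, and $\T:=[-\pi,\pi]^d$. The letter $z$ always denotes a unit vector of $\Z^d$, and $z>0$ means $z\in\{e_1,\dots,e_d\}$. An \emph{edge} is a pair of neighboring sites of $\Z^d_*$.

The operator $\Pi_{yy'}$ exchanges the coordinates $\eta(y)$ and $\eta(y')$, and $\cL_0:=\sum_{\text{edges}}(\Pi_{yy'}-1)$. Let $\sigma_z$ be the permutation of $\Z^d_*$ given by $\sigma_zy=y+z$ for $y\ne-z$ and $\sigma_z(-z)=z$. For $k\in\C^d$ we put
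\[
T_zu(\eta):=u(\eta\circ\sigma_z),\qquad c_z:=1-\eta(z),\qquad\nabla^k_z:=e^{ik\cdot z}T_z-1,\qquad\nabla_z:=\nabla_z^0 .
\]
Then $T_z$ is unitary with inverse $T_{-z}$, and $T_zc_{-z}=c_zT_z$. The operator
\[
H_k:=-\cL_0-\sum_zc_z\nabla^k_z=-\cL_0+\sum_{z>0}\nabla^k_{-z}\,c_z\,\nabla^k_z
\]
satisfies $e^{-tH_k}u(\eta)=E_\eta[e^{ik\cdot X_t}u(\eta_t)]$. Its adjoint is $H_{\bar k}$, and $\E[g\,H_ku]=\E[u\,H_{-k}g]$. We write $H:=H_0$ and, for real $k$, $\cE_k(u):=\langle u,H_ku\rangle$. The kernel of $H$ consists of the constants.

The functions $\psi_A:=\prod_{y\in A}(\eta(y)-\rho)/\sqrt\chi$, for finite $A\subset\Z^d_*$, form an orthonormal basis of $L^2(\PP)$. We write $\hat u(A)$ for the coefficients of $u$, and define the degree by $N\psi_A=|A|\psi_A$. It commutes with $\Pi_{yy'}$ and $T_z$. For $m\in\R$ let
\[
\|u\|_m:=\|(1+N)^mu\|,\qquad [u]_m^2:=\frac12\sum_{\text{edges}}\|(\Pi_{yy'}-1)u\|_m^2 .
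\]
For real $k$ we thus have $\cE_k(u)=[u]_0^2+\sum_{z>0}\|c_z\nabla_z^ku\|^2$. Let $\cH_m$ be the Hilbert space with norm $\|\cdot\|_m$. Local functions are dense in it. Unless stated otherwise, functions belong to $\cH_\infty:=\bigcap_m\cH_m$. Since $0\le-\cL_0\le4dN$, we have $[u]_m\le C\|u\|_{m+1/2}$, and $\cL_0$ is bounded from $\cH_{m+1}$ to $\cH_m$.

Let $\partial_yu$ be the value of $u$ at $\eta(y)=1$ minus its value at $\eta(y)=0$, and let $\Phi_y$ be the operator that flips $\eta(y)$. The operators $\partial_y$, $\Phi_y$ and $c_z$ change the degree by at most one, and are bounded on every $\cH_m$. One has $\sqrt\chi\,\partial_y\psi_A=\mathbf 1_{y\in A}\psi_{A\setminus\{y\}}$. For $q\in\T$ put
\[
a_q:=\sum_{y\in\Z^d_*}e^{iq\cdot y}\partial_y,\qquad\omega(q):=\sum_z(1-\cos q\cdot z)\ge c|q|^2 .
\]
By Parseval's identity, $u\mapsto(a_qu)_{q\in\T}$ is bounded from $\cH_{m+1/2}$ to $L^2(\T;\cH_m)$.

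Finally, the local drift is $w:=\sum_zz\,c_z$, and the quenched mean is $\fm_t:=E_\eta[X_t]=\int_0^te^{-sH}w\,ds$. By symmetry, $\langle\xi\cdot w,e^{-tH}\xi'\cdot w\rangle=\cC(t)\,\xi\cdot\xi'$ for $\xi,\xi'\in\R^d$, where $\cC(t)>0$. We recall from \cite{KV,KLO} that
\begin{equation}\label{e.D}
D=1-\rho-\int_0^\infty\cC(t)\,dt=\inf_{f\text{ real, local}}\Big\{[f]_0^2+\sum_{z>0}\|c_z(e_1\cdot z+\nabla_zf)\|^2\Big\}.
\end{equation}

\section{Diffusive decay of the tilted environment}\label{s.core}

Let $g_t=g_t(k):=e^{-tH_k}1=E_\eta[e^{ik\cdot X_t}]$, so that $\varphi_t=\E[g_t]$. Both are entire in $k$, and $\varphi_t$ is even. By Lemma~\ref{l.semi} below, $|\varphi_s(k)|\le C$ when $s\le t$ and $|k|\le(1+t)^{-1/2}$. The Schwarz lemma then gives $\delta\in(0,1)$ such that
\[
|\varphi_s(k)-1|\le\tfrac12\qquad\text{for }s\le t\text{ and }k\in\cK_t:=\{k\in\C^d:|k|\le\delta(1+t)^{-1/2}\}.
\]
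On $\cK_t$ we define
\[
\Lambda_t:=\log\varphi_t,\qquad\lambda_t:=-\dot\Lambda_t,\qquad h_t:=g_t/\varphi_t,\qquad v_t:=\dot h_t=-(H_k-\lambda_t)h_t .
\]
Note that $\E[v_t]=0$. For imaginary $k$, the function $h_t$ is the density of the law of $\eta_t$ when the stationary process is weighted by $e^{-ik\cdot X_t}$. The next result says that this law settles down at the diffusive rate.

\begin{prop}\label{p.core}
For all $m\ge0$, $t\ge0$ and $k\in\cK_t$,
\[
\|v_t\|_m+(1+t)^{1/2}[v_t]_m\le C(1+t)^{-1-d/4},\qquad|\ddot\Lambda_t|\le C(1+t)^{-2-d/2}.
\]
\end{prop}

\begin{proof}
For bounded $t$ this follows from $\partial_t^jg_t=e^{-tH_k}(-H_k)^j1$ and Lemma~\ref{l.semi}. We therefore take $t$ large.

We begin with a bound on $a_qv_t$. Let $\cA:=H_{k+q}+\omega(q)$, and let $S$ be the operator of Lemma~\ref{l.comm}, for which $a_qH_k=\cA a_q-S$. The map $s\mapsto g_s$ is smooth in $\cH_\infty$, and $a_q1=0$. Duhamel's formula in $L^2(\T;\cH_m)$ gives, for almost every $q$,
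\begin{equation}\label{e.G}
a_qg_s=G_s(q):=\int_0^se^{-(s-s')\cA}\,Sg_{s'}\,ds' .
\end{equation}
We pair the integrand with a test function and use \eqref{e.source}. We then apply \eqref{e.semi} to $H_{\bar k+q}$ with exponent $-m$, and to $H_k$ with exponent $m+1$. With $r:=|k|+|q|$ and $\omega=\omega(q)$, this yields
\begin{equation}\label{e.dom}
\|e^{-s\cA}Sg_{s'}\|_m\le Ce^{-\omega|s|/2}\big(|s|^{-1/2}+r\big)\big(|s'|^{-1/2}+r\big)
\end{equation}
for all $s,s'$ of modulus at most $2t$ in a fixed sector $\Sigma$ around the positive axis. Since $r\le C(t^{-1/2}+\omega^{1/2})$, the right side is at most $Ce^{-\omega|s|/4}|s|^{-1/2}(|s'|^{-1/2}+\omega^{1/2})$. Integrating along segments, we see that $G_s(q)$ is holomorphic in $s\in\Sigma$ and that
\begin{equation}\label{e.Gbound}
\|G_s(q)\|_m\le C\qquad(s\in\Sigma,\ |s|\le2t,\ q\in\T).
\end{equation}
Cauchy's estimate gives $\|\dot G_t(q)\|_m\le C/t$. In the same way \eqref{e.semi} gives $|\lambda_t|\le C/t$. Hence, for almost every $q$,
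\begin{equation}\label{e.av}
a_qv_t=\varphi_t^{-1}\big(\dot G_t(q)+\lambda_tG_t(q)\big),\qquad\|a_qv_t\|_m\le C/t .
\end{equation}

Next we compare the times $t$ and $s=t/2$. From $v_s=-(H_k-\lambda_s)h_s$ we get
\[
v_t=\frac{\varphi_s}{\varphi_t}\,e^{-(t-s)H_k}v_s+(\lambda_t-\lambda_s)h_t .
\]
Taking expectations shows that $|\lambda_t-\lambda_s|\le C\|v_s\|$. By \eqref{e.semi}, applied to $v_s$ and to $1$,
\begin{equation}\label{e.gradv}
[v_t]_m\le Ct^{-1/2}\|v_{t/2}\|_m .
\end{equation}
We now use the Nash inequality of Lemma~\ref{l.nash} for the centered function $(1+N)^mv_t$, with $R=\lfloor\eps\sqrt t\rfloor$. Since $a_q(1+N)^m=(2+N)^ma_q$, the bounds \eqref{e.av} and \eqref{e.gradv} give
\[
\|v_t\|_m\le C\eps\|v_{t/2}\|_m+C_\eps t^{-1-d/4}\qquad(t\ge4\eps^{-2}).
\]
Choose $\eps$ so that $C\eps\,2^{1+d/4}\le1/2$. As $\cK_t\subset\cK_{t/2}$, we can iterate down to bounded times. Together with \eqref{e.gradv}, this proves the first estimate.

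For the second one, the semigroup property gives $\varphi_{s+s'}=\E[g_s(-k)g_{s'}(k)]$, that is,
\[
\exp(\Lambda_{s+s'}-\Lambda_s-\Lambda_{s'})=\E[h_s(-k)h_{s'}(k)].
\]
Differentiating the logarithm in $s$ and $s'$, we find
\begin{equation}\label{e.Lambda}
\ddot\Lambda_{2s}=\frac{\E[v_s(-k)v_s(k)]}{\E[h_s(-k)h_s(k)]}-\frac{\E[v_s(-k)h_s(k)]\,\E[h_s(-k)v_s(k)]}{\E[h_s(-k)h_s(k)]^2}.
\end{equation}
For $s=t/2$, the quantity $\E[h_s(-k)h_s(k)]=\varphi_t/\varphi_{t/2}^2$ is bounded away from zero, so the first estimate concludes the proof.
\end{proof}

It remains to prove the lemmas. The first one controls the jumps of the tagged particle, including the forbidden ones, at the price of half a power of the degree. Estimates like \eqref{e.shift} appear in \cite{LOV}.

\begin{lem}\label{l.shift}
For all $m\in\R$ and all $z$,
\begin{equation}\label{e.shift}
\|(\Pi_{z,-z}-1)u\|_m\le C[u]_m,\qquad\|\nabla_zu\|_m\le C[u]_{m+1/2}.
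\end{equation}
For $k\in\T$ and $z>0$,
\begin{equation}\label{e.coer}
|k|\,\|u\|_{-1/2}+\|\nabla^k_zu\|_{-1/2}\le C\cE_k(u)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
If $y_0,\dots,y_j$ is a self-avoiding path in $\Z^d_*$, then $\Pi_{y_0y_j}$ is a product of the exchanges along its edges, each used at most twice. These are unitary, so
\begin{equation}\label{e.path}
\|(\Pi_{y_0y_j}-1)u\|\le2\sum_{i=1}^j\|(\Pi_{y_{i-1}y_i}-1)u\| .
\end{equation}
As $d\ge2$, a path of length four joins $z$ to $-z$. This gives the first bound in \eqref{e.shift}.

For the second, we may assume that $u$ has degree $n$. Order $\Z^d_*$ totally, in such a way that $y\cdot z$ is non-increasing. We transform $A$ into $\sigma_zA$ by moving its points one at a time in this order. Let $A_y$ be the set obtained by applying $\sigma_z$ to the points of $A$ that precede $y$. Since $\sigma_zy'$ always precedes $y'$, the map $A\mapsto A_y$ is injective and $\sigma_zy\notin A_y$. When $y\in A$, the next move exchanges $y$ and $\sigma_zy$ in $A_y$. By the Cauchy--Schwarz inequality,
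\[
\|\nabla_zu\|^2=\sum_{|A|=n}|\hat u(\sigma_zA)-\hat u(A)|^2\le n\sum_y\|(\Pi_{y,\sigma_zy}-1)u\|^2\le Cn[u]_0^2 .
\]

We turn to \eqref{e.coer}. Let $n_y$ be the orthogonal projection onto the span of the $\psi_A$ with $y\in A$. The function $(1-n_z)u$ does not depend on $\eta(z)$, whence
\[
(1-\rho)(1-n_z)u=(1-n_z)c_zu-(1-n_z)c_zn_zu .
\]
It follows that $\|u\|_{-1/2}\le C(\|c_zu\|_{-1/2}+\|n_zu\|_{-1/2})$. If $u$ has degree $n\ge1$, then $\sum_y\|n_yu\|^2=n\|u\|^2$. Hence one of the first $\lceil n/\eps^2\rceil$ sites $y$ of the ray $z,2z,3z,\dots$ satisfies $\|n_yu\|\le\eps\|u\|$. Also $\big|\|n_yu\|-\|n_{y'}u\|\big|\le\|(\Pi_{yy'}-1)u\|$. Summing along the ray gives $\|n_zu\|\le\eps\|u\|+C_\eps\sqrt n\,[u]_0$. We sum over the degrees and take $\eps$ small, which shows that for general $u$,
\[
\|u\|_{-1/2}\le C\big(\|c_zu\|_{-1/2}+[u]_0\big).
\]
Choose $z>0$ with $|e^{ik\cdot z}-1|\ge c|k|$. We have $(e^{ik\cdot z}-1)c_zu=c_z\nabla^k_zu-e^{ik\cdot z}c_z\nabla_zu$, so \eqref{e.shift} gives $|k|\|c_zu\|_{-1/2}\le C\cE_k(u)^{1/2}$. This bounds the first term in \eqref{e.coer}. The second is then bounded by \eqref{e.shift} and $\|(\nabla_z^k-\nabla_z)u\|_{-1/2}\le|k|\|u\|_{-1/2}$.
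\end{proof}

\begin{lem}\label{l.semi}
Let $m\in\R$. There is an open sector $\Sigma$ around the positive axis, of half-angle at most $\pi/3$, such that the following holds for $k=k_0+i\theta$ with $k_0\in\R^d$ and $|\theta|\le1$. The semigroup $e^{-tH_k}$ is holomorphic on $\cH_m$ for $t\in\Sigma$, and
\begin{equation}\label{e.semi}
\|e^{-tH_k}u\|_m+|t|^{1/2}[e^{-tH_k}u]_m\le Ce^{C|\theta|^2|t|}\|u\|_m .
\end{equation}
If moreover $m>0$, $t\ge0$ and $k_0\in\T$, then
\begin{equation}\label{e.tame}
\|e^{-tH_k}u\|\le C(1+|k_0|^2t)^{-m}e^{C|\theta|^2t}\|u\|_m .
\end{equation}
\end{lem}

\begin{proof}
By periodicity we may assume $k_0\in\T$. Let $M:=(n_0+N)^m$, with $n_0\ge1$ to be chosen. Then
\[
\tilde H_k:=MH_kM^{-1}=-\cL_0+\sum_{z>0}\nabla^k_{-z}\,\tilde c_z\,\nabla^k_z,\qquad\tilde c_z:=Mc_zM^{-1}.
\]
This is a bounded perturbation of $-\cL_0$, and $e^{-t\tilde H_k}=Me^{-tH_k}M^{-1}$ by the Dyson series. Let $c_z^+$ be the part of $c_z$ that raises the degree, and let $\varrho:=\big((n_0+N+1)/(n_0+N)\big)^m$. Then
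\[
\tilde c_z-c_z=c_z^+(\varrho-1)+(\varrho^{-1}-1)(c_z^+)^* .
\]
We have $|\varrho^{\pm1}-1|\le C(n_0+N)^{-1}$ and $|\varrho+\varrho^{-1}-2|\le C(n_0+N)^{-2}$, with $C$ independent of $n_0$. Therefore
\[
|\langle f',(\tilde c_z-c_z)f\rangle|\le C\|f'\|_{-1/2}\|f\|_{-1/2},\qquad
|\Re\langle f,(\tilde c_z-c_z)f\rangle|\le Cn_0^{-1}\|f\|_{-1/2}^2 .
\]
Write $\cE=\cE_{k_0}$. By \eqref{e.coer},
\[
|\langle u,\tilde H_{k_0}u\rangle|\le C\cE(u),\qquad\Re\langle u,\tilde H_{k_0}u\rangle\ge(1-Cn_0^{-1})\cE(u).
\]
The same inequality \eqref{e.coer} gives $\|\tilde c_z\nabla_z^{k_0}u\|+\|\tilde c_z^{\,*}\nabla_z^{k_0}u\|\le C\cE(u)^{1/2}$. Since $\nabla^k_z-\nabla_z^{k_0}$ has norm $O(|\theta|)$, we obtain
\[
|\langle u,(\tilde H_k-\tilde H_{k_0})u\rangle|\le C|\theta|\,\|u\|\,\cE(u)^{1/2}+C|\theta|^2\|u\|^2 .
\]
For $n_0$ and $b$ large, the operator $B:=\tilde H_k+b|\theta|^2$ thus satisfies
\begin{equation}\label{e.sect}
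c\,|\langle u,Bu\rangle|\le\tfrac12\big(\cE(u)+|\theta|^2\|u\|^2\big)\le\Re\langle u,Bu\rangle .
\end{equation}
So $B$ is $m$-sectorial in the sense of Kato, with an angle independent of $k$. Hence $e^{-tB}$ is a holomorphic contraction semigroup in a fixed sector, and $\|Be^{-tB}\|\le C/|t|$ in a smaller one \cite[Chapter IX]{Kato}. By \eqref{e.sect}, $[e^{-tB}u]_0^2\le C\|u\|^2/|t|$. This proves \eqref{e.semi}.

For \eqref{e.tame}, let $\|u\|_m=1$ and $u_t:=e^{-b'|\theta|^2t}e^{-tH_k}u$, with $b'$ large. Then $\|u_t\|_m\le C$. We use \eqref{e.sect} with exponent $0$, then \eqref{e.coer} and H\"older's inequality in the degree:
\[
\frac d{dt}\|u_t\|^2\le-\cE(u_t)\le-c|k_0|^2\|u_t\|_{-1/2}^2\le-c|k_0|^2\|u_t\|^{2+1/m}.
\]
Integrating gives \eqref{e.tame}.
\end{proof}

\begin{lem}\label{l.comm}
For $k\in\C^d$ with $|k|\le1$ and $q\in\T$, one has $a_qH_k=(H_{k+q}+\omega(q))a_q-S$, where $S=S^1+\dots+S^5$ and
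\begin{align*}
S^1&=\sum_z(e^{iq\cdot z}-1)\partial_z,&
S^2&=\sum_{\mathrm{edges}}(e^{iq\cdot y'}-e^{iq\cdot y})(\Pi_{yy'}-1)(\partial_y-\partial_{y'}),\\
S^3&=\sum_{z>0}e^{iq\cdot z}\,\nabla^{k+q}_{-z}\Phi_z\nabla^k_z,&
S^4&=-\sum_{z>0}e^{ik\cdot z}(e^{iq\cdot z}-1)\nabla^{k+q}_{-z}c_z\partial_zT_z,\\
&&S^5&=-\sum_{z>0}e^{-ik\cdot z}(e^{-iq\cdot z}-1)T_{-z}\partial_zc_z\nabla^k_z .
\end{align*}
The identity holds on local functions, and on $\cH_\infty$ for almost every $q$. For $m\ge0$ and $r=|k|+|q|$,
\begin{equation}\label{e.source}
|\langle g,Su\rangle|\le C\big([g]_{-m}+r\|g\|_{-m}\big)\big([u]_{m+1}+r\|u\|_{m+1}\big).
\end{equation}
\end{lem}

\begin{proof}
Since $\partial_y\Pi_{yy'}=\Pi_{yy'}\partial_{y'}$,
\[
a_q\Pi_{yy'}-\Pi_{yy'}a_q=(e^{iq\cdot y'}-e^{iq\cdot y})\,\Pi_{yy'}(\partial_y-\partial_{y'}).
\]
Write $\Pi_{yy'}=1+(\Pi_{yy'}-1)$ on the right side and sum over the edges. The first part gives $-\omega(q)a_q+S^1$, where $S^1$ accounts for the missing bonds at the origin. Hence $a_q\cL_0=(\cL_0-\omega(q))a_q+S^1+S^2$. Next, $\partial_{\sigma_zy}T_z=T_z\partial_y$ and $\partial_zc_z=c_z\partial_z-\Phi_z$ give
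\[
a_q\nabla^k_z=\nabla^{k+q}_za_q+e^{ik\cdot z}(e^{iq\cdot z}-1)\partial_zT_z,\qquad a_qc_z=c_za_q-e^{iq\cdot z}\Phi_z .
\]
Moving $a_q$ through the three factors of $\nabla^k_{-z}c_z\nabla^k_z$ produces $-S^5$, $-S^3$ and $-S^4$. This proves the identity on local functions.

By \eqref{e.shift},
\[
\|\nabla_z^{\bar k+q}g\|_{-m-1/2}\le C([g]_{-m}+r\|g\|_{-m}),\qquad\|\nabla_z^ku\|_{m+1/2}\le C([u]_{m+1}+r\|u\|_{m+1}).
\]
This bounds $S^3$, $S^4$ and $S^5$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e.S2}
|\langle g,S^2u\rangle|\le C|q|\,[g]_{-m}\Big(\sum_y\|\partial_yu\|_m^2\Big)^{1/2}\le C|q|\,[g]_{-m}\|u\|_{m+1/2}.
\end{equation}
Finally, $B_z:=\partial_z-\partial_{-z}$ anticommutes with $\Pi_{z,-z}$, so that
\begin{equation}\label{e.S1}
S^1=\sum_{z>0}\Big\{\frac i2\sin(q\cdot z)\big((1-\Pi_{z,-z})B_z+B_z(1-\Pi_{z,-z})\big)+(\cos q\cdot z-1)(\partial_z+\partial_{-z})\Big\}.
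\end{equation}
The first bound in \eqref{e.shift} now completes the proof of \eqref{e.source}. In particular $S$ is continuous on $\cH_\infty$, uniformly in $q$, and the identity extends by density.
\end{proof}

The last lemma is a Nash inequality. It comes from the formula for the total spin in the Heisenberg ferromagnet. For an integer $R\ge2$, let $F_R(q):=|R^{-d}\sum_{y\in[0,R)^d\cap\Z^d}e^{iq\cdot y}|^2$. On $\T$,
\[
F_R(q)\le\min\Big(1,\,C\prod_j(1+R|q_j|)^{-2}\Big),\qquad\int_\T F_R(q)\frac{dq}{(2\pi)^d}=R^{-d}.
\]

\begin{lem}\label{l.nash}
If $\E[u]=0$ and $R\ge2$, then
\[
\|u\|^2\le CR^2[u]_0^2+\frac{\chi}{1-R^{-d}}\int_\T F_R(q)\|a_qu\|^2\frac{dq}{(2\pi)^d}.
\]
\end{lem}

\begin{proof}
Let $Q$ be a cube of side $R$, with the origin removed if it is there. For $y\ne y'$, the operator $\chi(\partial_y^*\partial_{y'}+\partial_{y'}^*\partial_y)$ equals $\Pi_{yy'}-1$ plus the projection onto the $\psi_A$ with $|A\cap\{y,y'\}|=1$. Expanding the square, we obtain
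\[
\chi\Big\|\sum_{y\in Q}\partial_yu\Big\|^2+\frac12\sum_{\{y,y'\}\subset Q}\|(\Pi_{yy'}-1)u\|^2=\sum_A|A\cap Q|\,\big(|Q|-|A\cap Q|+1\big)|\hat u(A)|^2 .
\]
The weight on the right is at least $|Q|\ge R^d-1$ whenever $A$ meets $Q$. We sum over the cubes of a partition of $\Z^d$. The right side is then at least $(R^d-1)\|u\|^2$.

Join $y$ to $y'$ by adjusting the coordinates one after the other. If this path meets the origin, make a detour of bounded length and erase loops. Each path has length at most $CR$, and each edge lies on at most $CR^{d+1}$ paths. By \eqref{e.path}, the exchange terms add up to at most $CR^{d+2}[u]_0^2$. It remains to average over the $R^d$ translates of the partition and to use Parseval's identity.
\end{proof}

\section{Local limit theorem: proof of the upper bounds in Theorems~\ref{t.llt} and~\ref{t.exp}}\label{s.llt}

We first expand $\Lambda$ and $h$ in powers of $k$. We then propagate the result to the frequencies outside $\cK_t$, and finally invert the Fourier transform.

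\subsection{Taylor expansions}

Let $f^{(n)}$ be the homogeneous part of degree $n$ in $k$ of a holomorphic function $f$, and let $f^{(\ge n)}:=f-\sum_{j<n}f^{(j)}$. Proposition~\ref{p.core}, Cauchy's estimates and the Schwarz lemma give, on $\cK_s$,
\begin{equation}\label{e.taylor}
\begin{aligned}
|\ddot\Lambda^{(\ge n)}_s|&\le C|k|^n(1+s)^{n/2-2-d/2},\\
\|v_s^{(\ge n)}\|_m+(1+s)^{1/2}[v_s^{(\ge n)}]_m&\le C|k|^n(1+s)^{n/2-1-d/4}.
\end{aligned}
\end{equation}
The same bounds hold for $\ddot\Lambda_s^{(n)}$ and $v_s^{(n)}$, and then for all $k\in\C^d$. Hence the following homogeneous polynomials are well defined:
\begin{gather*}
\alpha_n:=\dot\Lambda_0^{(n)}+\int_0^\infty\ddot\Lambda_s^{(n)}ds\quad(n<d+2),\qquad
\beta_n:=-\int_0^\infty s\,\ddot\Lambda^{(n)}_sds\quad(n<d),\\
\phi_n:=\int_0^\infty v_s^{(n)}ds\quad(n<d/2).
\end{gather*}
They vanish for $n=0$, and $\alpha_n=\beta_n=0$ for odd $n$. The $\phi_n$ take values in $\cH_\infty$; they are the stationary correctors.

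Let $1\le\tau\le t$, $t\ge2$ and $k\in\cK_\tau$. We integrate \eqref{e.taylor} over $[\tau,\infty)$ for the degrees just listed, and over $[0,\tau]$ for the remainders. As $|k|\le\tau^{-1/2}$, this gives
\begin{equation}\label{e.three}
\begin{gathered}
\dot\Lambda_\tau=\sum_{n<d+2}\alpha_n+O\big(\tau^{-1-d/2}L(t)\big),\qquad
\Lambda_\tau-\tau\dot\Lambda_\tau=\sum_{n<d}\beta_n+O\big(\tau^{-d/2}L(t)\big),\\
\Big\|h_\tau-1-\sum_{n<d/2}\phi_n\Big\|\le C\tau^{-d/4}L(t).
\end{gathered}
\end{equation}
A logarithm arises only when a remainder starts exactly at the degree $d+2$, $d$ or $d/2$ respectively, which requires $d$ to be even.

The lowest orders are explicit. We have $\dot\Lambda_0^{(2)}=-(1-\rho)\,k\cdot k$ and $v_s^{(1)}=ie^{-sH}(k\cdot w)$. By \eqref{e.Lambda},
\begin{equation}\label{e.C}
\ddot\Lambda_s^{(2)}=\cC(s)\,k\cdot k .
\end{equation}
Thus $\alpha_2=-D\,k\cdot k$ by \eqref{e.D}, and $\cC(s)\le C(1+s)^{-1-d/2}$. Using \eqref{e.taylor} again, we get
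\begin{gather}
|\lambda_\tau-D\,k\cdot k|\le C\big(|k|^2\tau^{-d/2}+|k|^4\ell(t)\big),\label{e.lambda}\\
\|h_\tau-1-ik\cdot\fm_\tau\|\le C|k|^2\sqrt\tau,\qquad
\|e_1\cdot\fm_\tau\|^2=\int_0^\tau\!\!\int_0^\tau\cC(s+s')\,ds\,ds'\le C\ell(t).\label{e.first}
\end{gather}

\subsection{All frequencies}

Let $t\ge2$, $\Re k\in\T$ and $|\Im k|\le1$, and put $\xi:=\sqrt t\,k$. We say that a number, or an element of $L^2(\PP)$, is $O^*(\epsilon)$ if for every $n$ its norm is at most
\[
C_n\,\epsilon\,(1+|\xi|)^{-n}e^{C_n|\Im\xi|^2}.
\]
This property is preserved under multiplication by powers of $1+|\xi|$. Both $e^{-D\xi\cdot\xi}$ and, by \eqref{e.tame}, $g_t$ are $O^*(1)$. We claim that there are polynomials $\hat{\mathsf Q}_j$ and $\hat{\mathsf P}_j$, the latter with coefficients in $L^2(\PP)$, such that $\hat{\mathsf Q}_0=\hat{\mathsf P}_0=1$ and
\begin{align}
\varphi_t&=e^{-D\xi\cdot\xi}\sum_{j<d/2}t^{-j}\hat{\mathsf Q}_j(\xi)+O^*\big(t^{-d/2}L(t)\big),\label{e.Fa}\\
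g_t&=e^{-D\xi\cdot\xi}\sum_{j<d/2}t^{-j/2}\hat{\mathsf P}_j(\xi)+O^*\big(t^{-d/4}L(t)\big),\label{e.Fq}\\
g_t&=e^{-D\xi\cdot\xi}+O^*\big(\sqrt{\ell(t)/t}\big).\label{e.Fq1}
\end{align}
If $t$ is bounded or $|\xi|\ge t^{1/10}$, then any quantity that is $O^*(1)$ is also $O^*(t^{-d})$, and there is nothing to prove. Otherwise, set
\[
\tau:=\frac{\delta^2t}{4(1+|\xi|^2)},\qquad\lambda:=\lambda_\tau .
\]
For large $t$ we have $1\le\tau\le t/4$ and $k\in\cK_{2\tau}$. Moreover $t/\tau\le C(1+|\xi|^2)$. By \eqref{e.lambda},
\begin{equation}\label{e.lambda2}
|\lambda-D\,k\cdot k|\le C(1+|\xi|)^4\,\ell(t)\,t^{-2}\le C/t .
\end{equation}
If $s,s'\in[0,t]$ and $s+s'\ge t/2$, then one of the two is at least $t/4$. So \eqref{e.lambda2}, \eqref{e.tame} and Proposition~\ref{p.core} give
\begin{equation}\label{e.conv}
e^{-s'\lambda}e^{-sH_k}v_\tau=O^*(t^{-1-d/4}).
\end{equation}

For $s\ge\tau$ we have $(\partial_s+\lambda)g_s=\varphi_\tau e^{-(s-\tau)H_k}v_\tau$. We integrate up to time $t$ and use \eqref{e.conv}:
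\begin{equation}\label{e.gt}
g_t=e^{\Xi}h_\tau+O^*(t^{-d/4}),\qquad\Xi:=\Lambda_\tau+(t-\tau)\dot\Lambda_\tau .
\end{equation}
For the average, the error is squared. Indeed, for $s\ge2\tau$,
\[
(\partial_s+\lambda)^2\varphi_s=\varphi_\tau^2\,\E\big[v_\tau(-k)\,e^{-(s-2\tau)H_k}v_\tau(k)\big].
\]
Integrating twice from $2\tau$, and using \eqref{e.conv} and Proposition~\ref{p.core}, we get
\[
\varphi_t=e^{-(t-2\tau)\lambda}\varphi_{2\tau}\big(1+(t-2\tau)(\lambda-\lambda_{2\tau})\big)+O^*(t^{-d/2}).
\]
The bound on $\ddot\Lambda$ gives $\lambda-\lambda_{2\tau}=O(\tau^{-1-d/2})$ and $\Lambda_{2\tau}=\Lambda_\tau-\tau\lambda+O(\tau^{-d/2})$. Therefore
\begin{equation}\label{e.phit}
\varphi_t=e^\Xi+O^*(t^{-d/2}).
\end{equation}
By \eqref{e.three},
\[
\Xi=-D\,\xi\cdot\xi+\sum_{1\le j<d/2}t^{-j}\big(\alpha_{2j+2}(\xi)+\beta_{2j}(\xi)\big)+O\big((1+|\xi|)^{d+2}t^{-d/2}L(t)\big).
\]
All terms but the first are bounded, because $|\xi|\le t^{1/10}$. Expanding the exponential in \eqref{e.phit} gives \eqref{e.Fa}. Inserting the same expansion in \eqref{e.gt}, with the last estimate of \eqref{e.three}, gives \eqref{e.Fq}. Finally, \eqref{e.first} gives $\|h_\tau-1\|\le C|k|\sqrt{\ell(t)}$, and hence \eqref{e.Fq1}.

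\subsection{Fourier inversion}

For $\theta\in\R^d$ and $k=k_0+i\theta$,
\[
p_t(\eta,x)=\int_\T e^{-ik\cdot x}g_t(k)\frac{dk_0}{(2\pi)^d}.
\]
When integrated over $k_0\in\R^d$, the main terms in \eqref{e.Fa}--\eqref{e.Fq1} give $\gamma_t(x)$ times polynomials in $x/\sqrt t$, whatever $\theta$ is. This defines $\mathsf P_j$ and $\mathsf Q_j$. For $k_0\notin\T$, these main terms obey the bound $O^*(t^{-d})$. An error $O^*(\epsilon)$ contributes at most
\[
C\epsilon\,t^{-d/2}e^{\theta\cdot x+C_{d+1}|\theta|^2t}.
\]
We may assume $C_{d+1}\ge1$ and take $\theta=-x/(2C_{d+1}(t+|x|))$. The contribution is then at most $C\epsilon\,\Gamma_t(x)$. This proves \eqref{e.expq}, \eqref{e.expa} and the first bound in \eqref{e.llt}. The second one follows from \eqref{e.Fa} in the same way.

To prove \eqref{e.as}, let $k\in\T$ and $f_t:=g_t-e^{-Dt|k|^2}$. For large $t$ and $|\xi|\le t^{1/10}$, the bounds \eqref{e.lambda2} and \eqref{e.conv} give
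\[
\dot f_t+D|k|^2f_t=(D|k|^2-\lambda)g_t+\varphi_\tau e^{-(t-\tau)H_k}v_\tau=O^*(t^{-3/2}).
\]
In the remaining cases the same bound follows from $\dot g_t=-e^{-tH_k}H_k1=O^*(1)$. With \eqref{e.Fq1}, we get $\dot f_t=O^*(t^{-3/2}\ell(t)^{1/2})$. We bound $\sup_{T\le t\le2T}|f_t|$ by $|f_T|+\int_T^{2T}|\dot f_t|\,dt$ and integrate over $k$, to obtain
\[
\Big\|\sup_{T\le t\le2T}\ \sup_x|p_t(\cdot,x)-\gamma_t(x)|\Big\|\le CT^{-(d+1)/2}\ell(T)^{1/2}.
\]
Chebyshev's inequality and the Borel--Cantelli lemma along $T=2^n$ give \eqref{e.as}. \qed

\section{Growth of the cumulants: proof of Theorem~\ref{t.cum}}\label{s.cum}

We pass to the limit in Duhamel's formula \eqref{e.G}, and then use the fact that Lemma~\ref{l.nash} has the sharp constant. Two lemmas are proved at the end of the section. All wave vectors are real, except in the last step of the proof.

For $u\in L^2(\PP)$, let $\|u\|_*:=\sup\{|\langle g,u\rangle|:\cE_0(g)\le1\}=\|H^{-1/2}u\|$, and let $\langle\cdot,\cdot\rangle_*$ be the associated scalar product. If $\|u\|_*<\infty$, then $\langle\xi\cdot w,u\rangle_*=\lim_{T\to\infty}\langle\xi\cdot\fm_T,u\rangle$.

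By \eqref{e.taylor}, $[\dot\fm_s]_m$ is integrable in $s$. By \eqref{e.shift}, $(1-\Pi_{z,-z})\fm_T$ therefore converges in every $\cH_m$ as $T\to\infty$, and so does
\[
\xi\cdot z+\nabla_z(\xi\cdot\fm_T)\longrightarrow U^\xi_z .
\]
Since $\E[c_z\nabla_zf]=-\E[(z\cdot w)f]$, formula \eqref{e.D} gives $\E[c_zU_z^\xi]=D\,\xi\cdot z$.

\begin{proof}[Proof of Theorem~\ref{t.cum}]
Fix $\xi,\zeta\in\R^d$ with $|\xi|<\delta/2$. Put $k=\xi/\sqrt t$ and $q=\zeta/\sqrt t$, and let $t\to\infty$. Write
\[
\mu_0:=D|\xi|^2,\qquad\mu:=D|\xi+\zeta|^2+|\zeta|^2 .
\]

Consider a family $Y_t\in L^2(\PP)$. We say that it has \emph{value} $\mathsf y$ if $Y_t=t^{-1/2}Z_t+t^{-1}Z'_t$, where $Z_t\to Z\in L^2(\PP)$ in the norm $\|\cdot\|_*$, $Z_t'\to Z'$ in $L^2(\PP)$, and
\[
\mathsf y=\E[Z']-i\langle(\xi+\zeta)\cdot w,Z\rangle_* .
\]
In that case Lemma~\ref{l.homog} shows that, for every $s'>0$,
\begin{equation}\label{e.value}
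t\,e^{-s't\cA}Y_t\to e^{-s'\mu}\,\mathsf y\quad\text{in }L^2(\PP).
\end{equation}
For example, suppose that $f_t\to f$ in $\cH_{1/2}$. By \eqref{e.shift}, $\|\nabla_{-z}f\|_*\le C\|f\|_{1/2}$. Writing $\nabla_{-z}^{k+q}=\nabla_{-z}+(e^{-i(k+q)\cdot z}-1)T_{-z}$, we see that
\begin{equation}\label{e.example}
t^{-1/2}\nabla^{k+q}_{-z}f_t\quad\text{has value}\quad-i\,\E[U_z^{\xi+\zeta}f].
\end{equation}

Fix $s\in(0,2]$, and let $u:=g_{st}$ and $\mathsf e:=e^{-s\mu_0}$. We compute the value of $Su$. By \eqref{e.taylor},
\[
\|h_{st}-1\|_m\le C|k|\log t,\qquad[h_{st}-1-ik\cdot\fm_{st}]_m\le C|k|^2\log t .
\]
Also $\varphi_{st}\to\mathsf e$. Hence, in every $\cH_m$,
\[
u\to\mathsf e,\qquad\sqrt t\,\nabla^k_zu\to i\mathsf e\,U_z^\xi,\qquad\sqrt t\,(1-\Pi_{z,-z})u\to i\mathsf e\lim_{T\to\infty}(1-\Pi_{z,-z})\,\xi\cdot\fm_T .
\]
In particular $\sum_y\|\partial_yu\|_m^2\to0$. So $S^2u$ and $S^4u$ have value $0$, by \eqref{e.S2} and \eqref{e.example}. By \eqref{e.example} and Lemma~\ref{l.deriv}, the value of $S^3u$ is
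\[
\mathsf e\sum_{z>0}\E[U_z^{\xi+\zeta}\Phi_zU_z^\xi]=-\mathsf e\,D'\,\xi\cdot(\xi+\zeta).
\]
Since $\E[\partial_z(c_zf)]=-\E[c_zf]/(1-\rho)$, the value of $S^5u$ is
\[
-\mathsf e\sum_{z>0}(\zeta\cdot z)\,\E[\partial_z(c_zU_z^\xi)]=\mathsf e\,\frac D{1-\rho}\,\xi\cdot\zeta .
\]
In \eqref{e.S1}, only the terms containing $B_z(1-\Pi_{z,-z})$ have a nonzero value. We have
\[
\tfrac12\E[B_z(1-\Pi_{z,-z})u]=\E[B_zu]=-\chi^{-1}\E[(z\cdot w)u],
\]
and $\sqrt t\,\E[(z\cdot w)u]\to i\mathsf e\,(1-\rho-D)\,\xi\cdot z$ by \eqref{e.D}. So $S^1u$ has value $\mathsf e\,\chi^{-1}(1-\rho-D)\,\xi\cdot\zeta$. Adding up, $Su$ has value $\mathsf e\,V$, where
\[
V=V(\xi,\zeta):=-D'\,\xi\cdot(\xi+\zeta)+\frac{1-D}\rho\,\xi\cdot\zeta=-D'|\xi|^2-\kappa\,\xi\cdot\zeta .
\]

We insert \eqref{e.value} in \eqref{e.G}, and use \eqref{e.dom} for dominated convergence. For $s\in(0,2)$,
\[
G_{st}(q)\to V\int_0^se^{-(s-s')\mu-s'\mu_0}\,ds'\quad\text{in }L^2(\PP).
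\]
By \eqref{e.Gbound} and Vitali's theorem, the derivatives in $s$ converge as well. We take for $a_qv_t$ the version given by \eqref{e.av}. Since $t\lambda_t\to\mu_0$, it follows that
\begin{equation}\label{e.avlim}
t\,a_qv_t\to Ve^{\mu_0-\mu}\quad\text{in }L^2(\PP).
\end{equation}

Set $I:=\chi(2\pi)^{-d}\int_{\R^d}V^2e^{2(\mu_0-\mu)}d\zeta$. Keeping only the component of degree one, we have $\|v_t\|^2\ge\chi(2\pi)^{-d}\int_\T|\E[a_qv_t]|^2dq$. Hence $\liminf t^{2+d/2}\|v_t\|^2\ge I$ by Fatou's lemma. Conversely, apply Lemma~\ref{l.nash} with $R=\lfloor\eps\sqrt t\rfloor$. By Proposition~\ref{p.core}, its first term is at most $C\eps^2t^{-2-d/2}$. For the second term we use \eqref{e.avlim}; domination is provided by \eqref{e.av} and $F_R(\zeta/\sqrt t)\le C_\eps\prod_j(1+|\zeta_j|)^{-2}$. As $F_R\le1$, we get $\limsup t^{2+d/2}\|v_t\|^2\le I+C\eps^2$. Therefore $t^{2+d/2}\|v_t\|^2\to I$.

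Now $h_t\to1$ in $L^2(\PP)$, $\E[v_t]=0$ and $v_t(-k)=\overline{v_t(k)}$. So \eqref{e.Lambda} gives $\ddot\Lambda_{2t}=(1+o(1))\|v_t\|^2$. After rescaling $\xi$ and $\zeta$ by $\sqrt2$, this reads
\[
t^{2+d/2}\,\ddot\Lambda_t(\xi/\sqrt t)\to\chi\int_{\R^d}V(\xi,\zeta)^2e^{\mu_0-\mu}\frac{d\zeta}{(2\pi)^d}.
\]
Since
\[
\mu-\mu_0=(1+D)\Big|\zeta+\frac{D\xi}{1+D}\Big|^2-\frac{D^2|\xi|^2}{1+D},
\]
the Gaussian integral equals $\Theta(\xi)$.

By Proposition~\ref{p.core}, the functions $t^{2+d/2}\ddot\Lambda_t(\xi/\sqrt t)$ are holomorphic and uniformly bounded in a complex neighborhood of $\xi=0$. By Vitali's theorem their Taylor coefficients converge, which is \eqref{e.cum}. Finally, $\kappa\le-1$ follows from $D\le1-\rho$ and from $D'\le0$, which is shown in Lemma~\ref{l.deriv}.
\end{proof}

\begin{lem}\label{l.homog}
Let $t\to\infty$ and $\sqrt t\,k\to\xi\in\R^d$, with $k$ real. For $u\in L^2(\PP)$, one has $e^{-tH_k}u\to e^{-D|\xi|^2}\E[u]$ in $L^2(\PP)$. If moreover $\|u\|_*<\infty$, then $\|e^{-tH_k}u\|\le C_\xi t^{-1/2}\|u\|_*$ for large $t$, and
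\[
\sqrt t\,e^{-tH_k}u\to-ie^{-D|\xi|^2}\langle\xi\cdot w,u\rangle_*\quad\text{in }L^2(\PP).
\]
\end{lem}

\begin{proof}
The operators $H_k$ are self-adjoint and non-negative, and $\cE_0(g)\le2\cE_k(g)+C|k|^2\|g\|^2$. The spectral theorem and duality give the stated bound.

For $u=1$, the first limit is contained in \eqref{e.Fq1}. Local functions form a core for $H$. So the functions $u=Hf$, with $f$ local, are dense among the centered elements of $L^2(\PP)$, and also dense for $\|\cdot\|_*$. For such a function,
\[
e^{-tH_k}u=H_ke^{-tH_k}f+e^{-tH_k}\sum_z(e^{ik\cdot z}-1)c_zT_zf .
\]
The first term is $O(1/t)$ and the second is $O(t^{-1/2})$, which proves the first limit in general. Now multiply by $\sqrt t$ and apply the first limit to $i\sum_z(\xi\cdot z)c_zT_zf$. The mean of this function is $-i\langle\xi\cdot w,f\rangle=-i\langle\xi\cdot w,u\rangle_*$. The second limit follows by density.
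\end{proof}

\begin{lem}\label{l.deriv}
One has $D'\le0$, and $\sum_{z>0}\E[U_z^{\xi'}\Phi_zU_z^\xi]=-D'\,\xi\cdot\xi'$ for all $\xi,\xi'\in\R^d$.
\end{lem}

\begin{proof}
Let $\rho'>\rho$, and let $\eta'$ have density $\rho'$. Keep each particle of $\eta'$ independently with probability $\rho/\rho'$, and call the result $\eta$. For a local function $f$, put $f'(\eta'):=\E[f(\eta)\mid\eta']$. The map $f\mapsto f'$ commutes with $\Pi_{yy'}$ and $T_z$, and $1-\eta'(z)\le1-\eta(z)$. By Jensen's inequality, the functional in \eqref{e.D} at $(\rho',f')$ is at most its value at $(\rho,f)$. So $D$ is non-increasing.

Since $U^\xi_{-z}=-T_{-z}U^\xi_z$, the sum in the statement is half of the sum over all $z$. It is therefore a bilinear form invariant under the symmetries of $\Z^d$, and it suffices to treat $\xi=\xi'=e_1$.

Identify the spaces $L^2$ at different densities through their bases $(\psi_A)$. Then $\cL_0$ and $T_z$ do not depend on the density. Write a real function as $U=U'+\psi_{\{z\}}U''$, where $U'$ and $U''$ do not depend on $\eta(z)$. Then
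\[
\|c_zU\|^2=\big\|\sqrt{1-\rho}\,U'-\sqrt\rho\,U''\big\|^2 .
\]
The derivative in $\rho$ of this expression, at fixed coefficients, is $-\E[U|_{\eta(z)=0}\,U|_{\eta(z)=1}]=-\E[U\Phi_zU]$.

The functions $e_1\cdot\fm_T$ form a minimizing sequence for \eqref{e.D}, where by density $f$ may be taken in $\cH_\infty$. Insert their coefficients in the functional at density $\rho'$, and let $T\to\infty$. We obtain a smooth function of $\rho'$ that lies above $D(\rho')$ and touches it at $\rho'=\rho$. As $D$ is differentiable \cite{LOV}, the two derivatives agree there, which is the claim.
\end{proof}

\section{Additional remarks}

\subsection{Optimality of the rates}

We prove \eqref{e.lower}. By \eqref{e.C} and \eqref{e.cum} with $n=1$, we have $\cC(s)\ge c(1+s)^{-1-d/2}$. Hence
\[
\int_0^\infty\min(s,t)\,\cC(s)\,ds\ge c\,\ell(t),\qquad\|e_1\cdot\fm_t\|^2\ge c\,\ell(t).
\]
Take $k=\eps t^{-1/2}e_1$, with $\eps$ small and fixed. By Poisson summation, $\sum_xe^{ik\cdot x}\gamma_t(x)=e^{-D\eps^2}+O(e^{-ct})$. On the other hand, \eqref{e.D}, \eqref{e.C} and \eqref{e.taylor} give
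\[
\Lambda_t(k)+D\eps^2=-\frac{\eps^2}t\int_0^\infty\min(s,t)\,\cC(s)\,ds+O\Big(\frac{\eps^4\ell(t)}t\Big).
\]
For small $\eps$, the Fourier transforms of $\bar p_t$ and $\gamma_t$ at $k$ thus differ by at least $c_\eps\ell(t)/t$. This is the second bound in \eqref{e.lower}.

The left side of the first bound is at least the distance from $g_t(k)$ to the constants, which is $\|g_t-\varphi_t\|$. By \eqref{e.first},
\[
\|g_t-\varphi_t\|\ge\tfrac12\|h_t-1\|\ge\tfrac12\,\eps\,t^{-1/2}\big(\|e_1\cdot\fm_t\|-C\eps\big).
\]
This completes the proof of Theorem~\ref{t.llt}.

\subsection{Where the expansion stops}

Suppose that a finite sum of the form in \eqref{e.expa} had error $o(t^{-d/2}L(t))\,\Gamma_t(x)$. Multiply by monomials, sum over $x$, and use Poisson summation. Each moment of $X_t/\sqrt t$, and hence each cumulant, would then be a polynomial in $1/t$ up to an error $o(t^{-d/2}L(t))$.

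Let $2n$ be the smallest even integer that is at least $d+2$. Integrating \eqref{e.cum} twice gives $t^{-n}\mathsf k_{2n}(t)\sim c_0\,t^{-d/2}L(t)$ with $c_0\ne0$. This is a half-integer power if $d$ is odd, and it carries a logarithm if $d$ is even. In both cases we reach a contradiction, which completes the proof of Theorem~\ref{t.exp}.

\subsection{What is not proved}

Our quenched bounds are in $L^2(\PP)$, so they do not contain the estimates on higher moments in \cite{GGM}. The constants are not claimed to be uniform as $\rho$ tends to $0$ or $1$. We do not claim that the logarithms in \eqref{e.as} and \eqref{e.expq} are optimal; for $d=2$, the one in \eqref{e.expq} is improved by \eqref{e.llt}.

\end{document}
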